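\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}[1]{\mathbb{CP}^{#1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Symplectic mapping classes of the quintic]{The symplectic mapping class group of the quintic three-fold is not finitely generated}
\author{Claude}
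\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symplectic mapping class group of a smooth quintic three-fold is not finitely generated, and that the abelianization of its Torelli subgroup has infinite rank.
The proof has four ingredients: homomorphisms defined by the rational curves in a mapping torus; a region of the quintic carrying a circle action whose reduced spaces are K3 orbifolds; a `finite type' theorem for the curves which cross this region vertically; and an explicit count of the remaining curves in the lowest degree where they occur.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Mirror symmetry context}

Let $M\subset\CP4$ be a smooth quintic three-fold, equipped with the Fubini--Study form $\omega$ in the hyperplane class $H$.
Sheridan \cite{Sh} proved Kontsevich's homological mirror symmetry conjecture \cite{Ko} for $M$: its split-closed derived Fukaya category is the derived category of the mirror quintic.
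One reason to want such an equivalence is to learn about the symplectic topology of $M$, and in particular about the group
\[ G:=\pi_0\,\mathrm{Symp}(M,\omega). \]

Algebraic geometry supplies elements of $G$, through the monodromy homomorphism $\pi_1(\mathcal U)\to G$, where $\mathcal U$ is the space of smooth quintics.
The group $\pi_1(\mathcal U)$ is finitely presented, and by work of Sullivan so is the smooth mapping class group of $M$.
Smith's survey \cite{Sm} discusses how far such finiteness properties might extend to symplectic mapping class groups.
Randal-Williams \cite[Section 1]{RW} asks whether monodromy is surjective for hypersurfaces in $\CP4$.

Mirror symmetry suggests that Calabi--Yau three-folds are wilder than this picture.
Clemens \cite{Cl} used rigid rational curves to show that the Griffiths group of a very general quintic has infinite rank, and Voisin \cite{Vo} extended the conclusion to very general non-rigid Calabi--Yau three-folds.
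A rational curve with normal bundle $\cO(-1)^{\oplus2}$ defines a spherical twist, whose action on $K$-theory remembers the Abel--Jacobi invariant of the curve.
One may therefore expect the mirror quintic to have infinitely many independent autoequivalences, and $M$ to have infinitely many independent symplectomorphisms.
In this paper we confirm the second expectation.
Mirror symmetry serves only as a guide, and none of the proofs depends on it.

Infinite generation is known in other settings.
Sheridan and Smith \cite{SS} and Smirnov \cite{Smi} established it for the smoothly trivial subgroup of the symplectic mapping class group of certain K3 surfaces.
Keating and Smith \cite{KS} established it for the compactly supported group of a Stein three-fold.
Among closed six-manifolds, Mak and Ruddat \cite{MR} found free abelian subgroups of large finite rank for the mirror quintic, and Keating, Smith and Wemyss \cite{KSW} found an example containing infinitely many disjoint Lagrangian spheres.

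\subsection{Statement of the main result}

Homology has rational coefficients unless we indicate otherwise.
Let $\cI\subset G$ be the {\bf Torelli subgroup}, consisting of the classes which act trivially on $H_*(M)$.

\begin{theorem}\label{thm:main}
The group $G$ is not finitely generated.
\end{theorem}

We deduce this from a more precise statement.
In Section \ref{sec:gw} we use rational curves of degree $d$ to define homomorphisms
\[ c_d:\cI\to H_3(M),\qquad d\ge1. \]
They play the role of the coefficients of the Abel--Jacobi invariant on the mirror.

\begin{theorem}\label{thm:tri}
For every $b\ge2$ there exists $\varphi_b\in\cI$ such that
\[ c_d(\varphi_b)=0\ \text{ for } d<b,\qquad c_b(\varphi_b)\neq0. \]
A finitely generated subgroup of $G$ contains only finitely many of the $\varphi_b$.
\end{theorem}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item The groups $\cI$ and $\ker(G\to\pi_0\mathrm{Diff}(M))$ have abelianizations of infinite rank.
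\item No finitely generated subgroup of $G$ contains all Dehn twists in Lagrangian spheres.
Hence the isotopy classes of Lagrangian spheres form infinitely many orbits under any finitely generated subgroup of $G$, and in particular under monodromy.
\end{enumerate}
\end{corollary}

\begin{remark}
The question of Randal-Williams thus has a negative answer for the quintic, and adjoining finitely many further mapping classes to the monodromy does not help.
We do not determine the action of $\varphi_b$ on the Fukaya category.
\end{remark}

The remainder of the introduction outlines the proof of Theorem \ref{thm:tri}.

\subsection{Symplectomorphisms from families of K3 surfaces}

By degenerating $M$ to a singular quintic with a $\C^*$-action, we find a large region of $M$ with a Hamiltonian circle action.
The action fixes a line $D$ at level $0$.
For $t>0$ the reduced space is a K3 orbifold $S$, whose symplectic class is
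\[ w_t=h+te,\qquad e=h-D. \]
We call this part of $M$ the {\bf neck}.
The classes $h$ and $e$ are not proportional, so there are infinitely many roots $V$ (classes of square $-2$) which become orthogonal to $w_t$ at some level.
If $h\cdot V=b$ and $e\cdot V=-p$, that level is $t=b/p$.

A complex structure on the reduced spaces is a path in the moduli space of Kähler K3 surfaces.
The root $V$ defines a wall of codimension three in this moduli space.
Swinging the path once around the wall gives a loop of symplectic manifolds, and hence an element of $G$.
One should think of it as a Dehn twist in a Lagrangian lens space lying over $V$, although we will not need that description.

The two-parameter families of K3 surfaces which arise here are those of Kronheimer \cite{Kr}.
The use of K3 surfaces to cut up a Calabi--Yau three-fold goes back to Tyurin; see \cite{DHT} for its role in mirror symmetry.

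\subsection{Vertical and horizontal curves}

When the neck is stretched, the holomorphic spheres in such a loop fall into two kinds.

A {\bf horizontal} curve projects onto a curve of class $\pm V$ in the K3 surface.
For small $b/p$, there are none of degree less than $b$.
In degree $b$ they are the sections of a conic bundle $XZ=f$ over $V$, where $f$ has $b+p$ zeroes and $X$ has degree $p$.
They form $\binom{b+p}{b}$ circles.
This is a relative of the wall-crossing for conic bundles studied in \cite{AAK}.

A {\bf vertical} curve crosses the neck in thin cylinders.
Vertical curves occur in all degrees, and we do not compute their contribution.
Instead we note that one of degree $d$ has at most $8d$ cylinders, so it sees the K3 surface at boundedly many points.
An inclusion--exclusion argument, like those used for knot invariants of finite type, then shows that their contribution is polynomial along a suitable sequence of roots $V_k=g^kV$.
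A high finite difference in $k$ removes it.
Since $h\cdot V_k=b+8k$, only $V_0$ has horizontal curves of degree $b$, and these survive.

\section{Gromov--Witten classes of families}\label{sec:gw}

\subsection{The definition}

We use the parametrized Gromov--Witten invariants of L\^e and Ono \cite{LO}, constructed with pseudocycles as in \cite[Sections 6.7 and 7.1]{MS}.
Since $c_1(M)=0$, bubbling has codimension two in any family, and no virtual techniques are needed.
For a different quantum analogue of the Johnson homomorphism, see \cite{RB}.

Let $\cE\to B$ be a symplectic fibre bundle with fibre $M$, over a closed oriented manifold of dimension at most $2$.
Because $H^1(M)=0$, the class $H$ extends to $\cE$, uniquely if $\dim B\le1$.
Choose generic fibrewise tame almost-complex structures depending on a point of $\CP1$.
Evaluation at $0,1,\infty$ makes the space of holomorphic maps of degree $d$ from $\CP1$ to the fibres into a pseudocycle of dimension $6+\dim B$.
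We set
\[ z_d(\cE):=d^{-2}\,(ev_0)_*\big(ev_1^*H\cdot ev_\infty^*H\big)\in H_{2+\dim B}(\cE)\cong H^4(\cE). \]
This is the class swept out by the rational curves of degree $d$.
As a cohomology class it is natural under pullback to points and loops in $B$.

When $B$ is a point, $z_d$ is $n_d$ times the class of a line, where $n_1=2875$.
Therefore
\[ c_d(\cE):=z_d(\cE)-\frac{n_d}{n_1}z_1(\cE) \]
restricts to zero on the fibres.
The mapping torus $\cE_\varphi$ of $\varphi\in\cI$ has a Wang sequence
\[ 0\to H_3(M)\to H_3(\cE_\varphi)\to H_2(M)\to0, \]
so we obtain a class $c_d(\varphi):=c_d(\cE_\varphi)\in H_3(M)$.

\begin{lemma}\label{lem:hom}
The map $c_d:\cI\to H_3(M)$ is a homomorphism, and $c_d(\psi\varphi\psi^{-1})=\psi_*c_d(\varphi)$ for $\psi\in G$.
\end{lemma}
\begin{proof}
Two elements of $\cI$ define a bundle over a wedge of two circles.
Pull it back to a surface $B$ of genus two, by a map which is surjective on $\pi_1$.
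The class $c_d(\cE)$ vanishes on the fibres, so it defines an element of $H^1(B;H^3(M))=\mathrm{Hom}(\pi_1B,H^3(M))$.
By naturality, its value on a loop is $c_d$ of the monodromy.
The second statement holds because conjugate elements have isomorphic mapping tori.
\end{proof}

\subsection{Triangular sequences}

\begin{definition}
A sequence $(\varphi_b)_{b\ge2}$ in $\cI$ is {\bf triangular} if $c_d(\varphi_b)=0$ for $d<b$ and $c_b(\varphi_b)\ne0$.
\end{definition}

\begin{lemma}\label{lem:fg}
A finitely generated subgroup $G_0\subset G$ contains only finitely many terms of a triangular sequence.
\end{lemma}
\begin{proof}
As above, there is a bundle $\cE$ over a closed surface whose monodromy group is $G_0$.
Suppose that $G_0$ contains infinitely many $\varphi_b$.
Since $H^4(\cE)$ is finite-dimensional, the corresponding classes $c_b(\cE)$ satisfy a non-trivial linear relation.
Let $b$ be the largest index occurring in it.
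Pulling the relation back to a loop with monodromy $\varphi_b$ gives $c_b(\varphi_b)=0$, a contradiction.
\end{proof}

To prove Theorems \ref{thm:main} and \ref{thm:tri}, it therefore suffices to construct a triangular sequence.
This will occupy Sections \ref{sec:neck}--\ref{sec:hor}.

\begin{proof}[Proof of Corollary \ref{cor:main}, given Theorem \ref{thm:tri}]
The image of $(c_d)_d:\cI\to\prod_dH_3(M)$ has infinite rank.
By results of Kreck and Su (see \cite[Section 2.3]{RW}), the smooth Torelli group of $M$ has a finite-index subgroup which is an extension of $H^3(M;\Z)$ by a finite group.
So the image of $\cI$ in it is finitely generated, and (1) follows.

Let $\tau_L$ denote the Dehn twist in a Lagrangian sphere $L$.
The vanishing cycles span $H_3(M)$, so for each $b$ there is one, say $L$, with $c_b(\varphi_b)\cdot[L]\neq0$.
Put $\psi_b:=\varphi_b\tau_L\varphi_b^{-1}\tau_L^{-1}=\tau_{\varphi_b(L)}\tau_L^{-1}$.
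Lemma \ref{lem:hom} and the Picard--Lefschetz formula give
\[ c_d(\psi_b)=\pm\big(c_d(\varphi_b)\cdot[L]\big)[L]. \]
So $(\psi_b)$ is triangular, and Lemma \ref{lem:fg} proves the first claim of (2).
The second follows, because spheres in the same orbit have conjugate twists.
\end{proof}

\section{The K3 neck}\label{sec:neck}

\subsection{A degenerate quintic}

Let $\R/\Z$ act on $\CP4$ with weights $(1,1,0,0,-1)$ in the coordinates $(x_0,x_1,y_0,y_1,z)$.
Denote its generator by $\xi$, and its moment map by
\[ t=\frac{|x|^2-|z|^2}{|x|^2+|y|^2+|z|^2}. \]
Take a general quintic of the form
\[ F=F_{1,4}(x,y)+zF_{2,2}(x,y)+z^2F_{3,0}(x), \]
where $F_{i,j}$ has bidegree $(i,j)$.
It has weight $1$, so $Y:=\{F=0\}\cap\{|t|<1\}$ is invariant, and so is its holomorphic volume form $\Omega_Y$.

The variety $Y$ is smooth.
Indeed, the base locus of these quintics is $\{x=0\}\cup\{y=z=0\}$.
The second component lies in $\{t=1\}$.
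Along the first, $dF$ vanishes only where $y=0$, that is, where $t=-1$.

Setting $q=zx$ defines an invariant holomorphic map
\[ \pi:Y\to S:=\{F_{1,4}(q,y)+F_{2,2}(q,y)+F_{3,0}(q)=0\}\subset\mathbb P(1,1,2,2). \]
The surface $S$ is a K3 orbifold with three $A_1$ points, at $y=0$.
It contains the smooth rational curve $D=\{q=0\}$, which avoids them.
With $h=c_1(\cO(1))$, we have $H|_Y=\pi^*h$, the class $2h$ is integral, and
\[ h^2=\tfrac32,\qquad h\cdot D=1,\qquad D^2=-2. \]
Near $D$, write $q=f\hat q$, where $f$ is a local equation for $D$.
Putting $x=X\hat q$ and $z=Z$ presents $\pi$ as the conic bundle
\begin{equation}\label{eq:conic}
XZ=f,
\end{equation}
on which the circle acts with weights $(1,-1)$.

For $0<t<1$, the level set is an orbifold circle bundle $P\to S$, with smooth total space and isotropy of order at most $2$.
The class of the reduced form is linear in $t$.
It tends to $h$ as $t\to0$, and to the class $2h-D$ of the pencil $[x_0:x_1]$ as $t\to1$.
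So it is
\[ w_t=h+te,\qquad e:=h-D, \]
and $e$ is the curvature class of $P$.

Let $N:=Y\cap\{-\frac12\le t\le\frac34\}$.
Symplectic parallel transport in a general pencil through $F$ embeds $N$ symplectically in the nearby smooth quintics.
We regard $N$ as a subset of $M$, and extend its complex structure to an $\omega$-compatible almost-complex structure on $M$.

\begin{lemma}\label{lem:period}
The form $\Omega_Y$ has period zero on the kernel of $H_3(N)\to H_3(M)$.
If $u:S^2\to N$ has $\pi_*[u]=V$, the period of $\Omega_Y$ on the $3$-cycle swept out by $u$ under the circle action is a fixed non-zero multiple of $\int_V\Omega_S$.
\end{lemma}
\begin{proof}
The holomorphic volume forms of the nearby quintics, restricted to $N$, converge to $\Omega_Y$.
This gives the first statement.
The second holds because $\iota_\xi\Omega_Y$ is the pullback of a non-zero holomorphic two-form $\Omega_S$.
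\end{proof}

\subsection{Moduli of K3 orbifolds}\label{subsec:moduli}

Let $\Lambda$ be the integral second cohomology of the minimal resolution of $S$.
Let $E_1,E_2,E_3\in\Lambda$ be the exceptional classes, and $\Lambda'$ their orthogonal complement.
The lattice $\langle D,E_1,E_2,E_3\rangle$ is primitive, since a non-empty set of disjoint smooth rational curves whose sum is divisible by $2$ has $8$ or $16$ members \cite{N1}.

Consider pairs $(\Pi,\kappa)$, where $\Pi\subset\Lambda'_\R$ is an oriented positive two-plane and $\kappa\in\Lambda'_\R$ is a positive vector orthogonal to it.
We require $\langle\kappa,\Pi\rangle$ to have the same orientation as it does for $S$.
These pairs form a bundle with fibre $\R^3\setminus0$ over the contractible space of positive three-planes.
A root other than $\pm E_i$ defines a {\bf wall}, on which it is orthogonal to $\langle\kappa,\Pi\rangle$.
The walls are locally finite and have codimension three.
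Their complement $\cT$ is therefore simply connected.

We use the Torelli theorem and the surjectivity of the period map in the following form (\cite[Chapter VIII]{BHPV}, \cite{KT}).
Each $(\Pi,\kappa)\in\cT$ determines a unique marked K3 surface with period $\Pi$, on which the $E_i$ are irreducible curves whose contraction has an orbifold Kähler form of class $\kappa$.
These orbifolds form a smooth family over $\cT$.
We write $\Pi_S$ for the period of $S$.

Suppose that $V\in\Lambda'$ is a root and $\langle V,E_1,E_2,E_3\rangle$ is primitive.
The points lying only on the wall of $V$ form a connected set, co-oriented by the projection of $V$ to $\langle\kappa,\Pi\rangle$.
So this wall has a well-defined {\bf meridian} in $\pi_2(\cT)$.
An isometry $g$ of $\Lambda$ which fixes the $E_i$ and preserves the orientation acts on $\cT$, and takes the meridian of $V$ to that of $gV$.

\subsection{Necks}

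Fix a small number $a>0$, to be specified in Section \ref{subsec:loops}.

\begin{definition}
A {\bf neck} consists of:
\begin{itemize}
\item a path $[a,\frac12]\to\cT$, giving a family of orbifolds $S_t$;
\item a circle bundle over this family, with curvature class $e$;
\item an invariant almost-complex structure $J$ on the circle bundle, which satisfies $dt(J\xi)<0$ and induces the given complex structure on each $S_t$.
\end{itemize}
Near the two ends, all of these are identified with the corresponding data of $N$.
The {\bf trivial neck} is $N\cap\{a\le t\le\frac12\}$.
\end{definition}

Substituting a neck for the trivial one gives a closed almost-complex six-manifold.
The fields $\xi$ and $J\xi$ span a foliation by holomorphic {\bf vertical cylinders}.
Starting from the bottom, these identify each $S_t$ with $S$, and so extend the projection $\pi$ over the neck.
At the top, this identification differs from the given one by an equivariant diffeomorphism of $P$, the {\bf holonomy}.

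The choice of $J$ is contractible.
The choice of circle bundle is connected, because $S$ is simply connected.
Hence the space of necks is connected, and its fundamental group $\Gamma$ surjects onto $\pi_2(\cT)$.
The group $\Gamma$ is abelian, since necks can be concatenated in the $t$-direction.

For $\fh\in\Gamma$, the loop of holonomies is a map $S^1\times P\to P$.
It defines the {\bf variation}
\[ \mathrm{var}(\fh):H_*(P)\to H_{*+1}(P), \]
which is additive in $\fh$.
Let $\Gamma_0:=\ker(\mathrm{var})$.
The monodromy of $\fh$ changes a cycle in $M$ by the variation of its intersection with $P$, so elements of $\Gamma_0$ act trivially on $H_*(M)$.

On any neck, choose closed two-forms $\sigma_t$ on $S_t$ of class $w_t$, and connection forms $\alpha_t$ with $d\alpha_t=\partial_t\sigma_t$, both standard near the ends.
Then
\[ \sigma:=\sigma_t+dt\wedge\alpha_t \]
extends $\omega$ to a closed two-form of class $H$.

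Let $\cD$ be the set of pairs $(t,\Pi)$ for which $\langle w_t,\Pi\rangle$ is a positive three-plane with the given orientation.
Its slices $\cD_t$ are contractible, being hemisphere bundles over the space of positive three-planes containing $w_t$.
To $(t,\Pi)$ we associate $(\Pi,\kappa)$, where $\kappa$ is the component of $w_t$ orthogonal to $\Pi$.
This pulls the walls back to $\cD$.

\begin{definition}
A neck is {\bf symplectic} if its path comes from a path $t\mapsto(t,\Pi(t))$ in $\cD$.
\end{definition}

In that case we take $\sigma_t$ to be a Kähler form plus the real part of a holomorphic two-form, or a convex combination of such forms.
It tames the complex structure of $S_t$, and $\sigma$ is symplectic.
Suppose a loop of symplectic necks is based at a neck which is connected to the trivial one through symplectic necks.
By Moser's theorem it defines a symplectic bundle with fibre $M$, and hence an element of $G$.

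\subsection{A unipotent symmetry}\label{subsec:g}

The orthogonal complement of $\langle h,D,E_1,E_2,E_3\rangle$ in $\Lambda$ has signature $(2,15)$, and its discriminant group has at most five generators.
By \cite[Corollary 1.13.5]{N2} it contains two orthogonal hyperbolic planes.
Let $(A,A^*)$ and $(A_0,A_0^*)$ be standard isotropic bases for them, and put
\[ A':=A_0+6h-D-20A_0^*. \]
Then $(A',A_0^*)$ is a standard basis of a hyperbolic plane orthogonal to $A$ and $A^*$.
We have $A'\cdot e=0$ and $A'\cdot h=8$.
The isometry
\[ g(x):=x+(x\cdot A)A'-(x\cdot A')A \]
fixes $e$ and the $E_i$.

\begin{lemma}\label{lem:roots}
Let $b\ge1$ and $p\ge8b$, with $p\equiv-3b\pmod8$.
There is a root $V\in\Lambda'$ such that the roots $V_k:=g^kV$ satisfy
\[ h\cdot V_k=b+8k,\qquad e\cdot V_k=-p. \]
Moreover $D\cdot V=b+p$, $\int_V\Omega_S\neq0$, and the lattices $\langle V_k,E_1,E_2,E_3\rangle$ and $\langle V,D,E_1,E_2,E_3\rangle$ are primitive.
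\end{lemma}
\begin{proof}
Write $p=8j-3b$ and put $W:=2jh+(b-3j)D$.
Then $h\cdot W=b$, $D\cdot W=b+p$, and
\[ W^2=-\tfrac18(p-b)(5b+3p)<-2. \]
Take $V:=W+A^*+mA$, where $2m=-2-W^2>0$.
Since $V\cdot A=1$, we have $V_k=V+kA'-k(V\cdot A')A$, which gives the intersection numbers.
Pairing with $A$ gives primitivity.
Finally, $V-W$ has positive square and is orthogonal to $h$.
By the Hodge index theorem it is not of type $(1,1)$ on $S$, whereas $W$ is.
\end{proof}

Next we realize $g$ by diffeomorphisms with disjoint supports.
For $\eps\in\{0,1\}^m$, write $|\eps|=\sum\eps_i$.

\begin{lemma}\label{lem:kummer}
There is a point of $\cT$, with orbifold $S^\flat$ and complex structure $J^\flat$, which has the following property for every $m$.
There are disjoint compact sets $\Sigma_1,\dots,\Sigma_m\subset S^\flat$ and mutually isotopic diffeomorphisms $g_i$, supported in $\Sigma_i$, such that:
\begin{enumerate}
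\item $g_i$ induces $g$ on cohomology, and lifts to $\hat g_i:P\to P$, supported over $\Sigma_i$;
\item for each $\eps$ there is a path of Kähler complex structures $J^\eps_\tau$ from $J^\flat$ to $(\prod g_i^{\eps_i})^*J^\flat$, which equals $J^\flat$ outside $\bigcup_{\eps_i=1}\Sigma_i$ and depends only on $\eps_i$ and $\tau$ on $\Sigma_i$;
\item this path, together with $\hat g^\eps:=\prod\hat g_i^{\eps_i}$, is homotopic to the $|\eps|$-fold concatenation of the path and lift for a single twist.
\end{enumerate}
\end{lemma}
\begin{proof}
Give $\R^4/\Z^4$, with coordinates $r_1,\dots,r_4$, its standard complex structure.
Let $S^\flat$ be its quotient by $\pm1$, with thirteen of the sixteen singular points resolved.
We choose the other three off the subtori $\{r_1=r_2=0\}$ and $\{r_1=r_4=0\}$.

The region $\{\frac18\le r_3\le\frac38\}$ embeds in $S^\flat$ as a collar of a three-torus.
That torus contains two-tori in the directions $(r_1,r_2)$ and $(r_1,r_4)$.
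The images of the two subtori above close up to cycles inside simply connected neighbourhoods of the exceptional curves, and these cycles are dual to the two-tori.
The four classes thus span two hyperbolic planes orthogonal to the $E_i$.
The primitive embedding in $\Lambda$ of the sum of these planes and $\langle E_1,E_2,E_3\rangle$ is unique up to isometry \cite[Theorem 1.14.4]{N2}.
So we can mark $S^\flat$ in such a way that the two-tori are $\pm A$ and $A'$, using the sign to obtain the correct orientation.

Let $\psi:\R\to\R$ be an odd function whose derivative is $1$-periodic and supported in $\pm(\frac18,\frac38)+\Z$.
The shear $r_1\mapsto r_1+\psi(r_3)$ is a diffeomorphism from $\R^4/\Z^4$ to another complex torus.
It commutes with $\pm1$, and is locally a translation off the support of $\psi'$.
Pulling back by it gives a Kähler complex structure $J_\psi$ on $S^\flat$, equal to $J^\flat$ off that support.

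Choose disjoint subcollars $\Sigma_i$, and let $\psi_i$ change by $\pm1$ across the $i$th one and be constant on the rest of $[0,\frac12]$.
The corresponding shear $g_i$ is a full twist along the $r_1$-circles.
It induces $g$ for the right choice of sign.
Because $e\cdot A=e\cdot A'=0$, the restriction of $P$ to the three-torus is pulled back from its quotient by the $r_1$-circle.
So the circle action lifts to $P$, and the twist lifts with the same support.

Take $J^\eps_\tau:=J_{\tau\sum\eps_i\psi_i}$ for $0\le\tau\le1$.
The isotopies and homotopies in the statement come from linear interpolation between functions $\psi$ with the same total change.
\end{proof}

We use a path in $\cT$ to base $\Gamma$ at the constant neck $S^\flat$.
The path for a single twist, followed by the identification $\hat g_i$, is a segment of neck which begins and ends with $(S^\flat,P)$.
Place this segment below a loop $\fh$, and its reverse above.
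This changes the marking of $\fh$ by $g$, after reversing the direction of the twist if necessary.
We obtain an action $\fh\mapsto g\fh$ on $\Gamma$, which covers the action of $g$ on $\pi_2(\cT)$.

\begin{lemma}\label{lem:var}
We have $(1-g)^3\Gamma\subset\Gamma_0$.
\end{lemma}
\begin{proof}
The maps $\hat g_1$ and $\hat g_2$ are isotopic and have disjoint supports.
So on $H_*(P)$ we have $(\hat g_1-1)^2=(\hat g_1-1)(\hat g_2-1)=0$.
The action of $g$ conjugates the variation by $\hat g_1^{\pm1}$, and this conjugation minus the identity therefore has cube zero.
\end{proof}

\section{Moduli spaces of spheres in long necks}\label{sec:long}

\subsection{Stretching the neck}

Put $I:=[2a,\frac25]$, so that $|I|\ge\frac14$.
Fix a small symplectic perturbation of the trivial neck, for which $S_t$ contains no compact holomorphic curve when $t\in\partial I$.
From now on, all necks agree with this one outside $I$.
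This does not change the homotopy type of the space of necks.

There is a unique $(1,0)$-form $\theta=\gamma\,dt+i\alpha$ which has $\theta(\xi)=i$ and vanishes on $\ker dt\cap J\ker dt$.
Here $\gamma>0$, and $\alpha$ is a connection form.
Fix a non-decreasing function $\beta(t)$ which vanishes for $t\le a/2$, has $\beta'=1$ on $[a,\frac12]$, and is constant for $t\ge\frac23$.
For $T\ge0$, define $J_T$ by replacing $\theta$ with
\[ \theta_T:=\theta+T\beta'(t)\,dt, \]
keeping the $(1,0)$-forms pulled back from $S_t$.
Outside the neck, $J_T$ is compatible with $\omega$.

On a $J_T$-complex line in the neck, let $A_h$ be the area form pulled back by $\pi$ from a Kähler metric on $S_t$, and let $A_v:=\mathrm{Re}\,\theta_T\wedge\mathrm{Im}\,\theta_T$.
Both are non-negative.
Since $\alpha_t-\alpha$ is horizontal, we have
\begin{equation}\label{eq:energy}
\sigma=\sigma_t+dt\wedge\alpha+O\big(T^{-1}\sqrt{A_hA_v}\big),\qquad dt\wedge\alpha=\frac{A_v}{\gamma+T}.
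\end{equation}
For large $T$ it follows that $\sigma\ge cA_v/T-CA_h$, with constants $c,C>0$.
Where the neck is symplectic, $\sigma\ge c(A_h+A_v/T)$.
In particular, $\sigma$ tames $J_T$ for a symplectic neck and large $T$.

\begin{definition}
The {\bf horizontal energy} of a $J_T$-holomorphic curve $u$ in a range of levels is the integral of $A_h$ over that part of $u$.
The {\bf flux} $\ell(t)\ge0$ is the integral of $\alpha$ over the part of $u$ at level $t$.
\end{definition}

Suppose that $u$ has bounded degree, and either the neck is symplectic or the horizontal energy in $I$ is bounded.
By \eqref{eq:energy}, the horizontal energy in the whole neck and $\int\ell\,dt$ are bounded independently of $T$.
The form $d\alpha$ is the sum of a horizontal two-form and the product of $dt$ with a horizontal one-form.
So by Stokes' theorem, $\ell$ is uniformly bounded as well.

\subsection{Compactness}

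\begin{lemma}\label{lem:compact}
Let $u_\nu$ be stable $J_{T_\nu}$-holomorphic maps of bounded degree, for a convergent sequence of necks and $T_\nu\to\infty$.
Assume that the necks are symplectic, or that the horizontal energy in $I$ is bounded.
After passing to a subsequence, there are finitely many levels $t_j$ in the interior of $I$, and non-zero effective divisors $C_j\subset S_{t_j}$, with the following properties.
\begin{enumerate}
\item The horizontal energy in $I$ concentrates at the $t_j$, with mass the area of $C_j$.
\item The flux converges to a step function $\ell:I\to\frac12\Z_{\ge0}$, which jumps by $e\cdot C_j$ at $t_j$.
\item The $\sigma$-area of the part of $u_\nu$ in $I$ converges to $\sum_jw_{t_j}\cdot C_j+\int_I\ell\,dt$.
\item The image of this part under $(t,\pi)$ converges, in the Hausdorff sense, to the union of the $\{t_j\}\times C_j$ and finitely many vertical segments.
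These end only on the $C_j$ or on $\partial I$.
At a level $t\ne t_j$ there are at most $2\ell(t)$ of them, each carrying positive flux.
\end{enumerate}
\end{lemma}
\begin{proof}
Give the neck the metric whose area form on complex lines is $A_h+A_v$.
It has bounded geometry, and the part of $u_\nu$ in a slab of $t$-width $2/T_\nu$ has bounded area.
Call a sequence of levels {\bf good} if the horizontal energy in the slabs around them, and the length of $\pi\circ u_\nu$ along them, tend to zero.
By the coarea formula and the Cauchy--Schwarz inequality, any sequence of intervals whose lengths tend to zero slowly enough contains good levels.

In the slabs around good levels, the curves subconverge to an integral current with vertical tangent planes and no interior boundary.
This is a finite sum of vertical annuli with positive multiplicities.
By monotonicity the convergence also holds in the Hausdorff sense.
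Each annulus contributes a positive element of $\frac12\Z$ to the flux.

Now consider the part of $u_\nu$ between two good levels $t'<t''$, where $t''-t'$ is less than a small constant.
Its projection $v_\nu$ is a surface in $S$, whose boundary has length $o(1)$ and lies in boundedly many balls of radius $o(1)$.
Its tangent planes are complex for structures close to that of $S_{t'}$.
So its area form is at most twice the restriction of the Kähler form of $S_{t'}$.
This inequality is all that is needed for the monotonicity lemma to apply to $v_\nu$.

Filling the boundary of $v_\nu$ by chains of area $o(1)$ produces a cycle.
Because integral homology classes are discrete, there is $\epsilon_1>0$ such that this cycle is null-homologous whenever $v_\nu$ has area less than $\epsilon_1$.
In that case the area is $o(1)$, and monotonicity keeps $v_\nu$ within $o(1)$ of its boundary.
Hence the limit of the horizontal energy is a finite sum of atoms, each of mass at least $\epsilon_1$.
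Away from them, the limit set consists of vertical segments, along which the flux is constant.

At an atom $t_j$, take good levels converging to $t_j$ from both sides.
The surfaces $v_\nu$ subconverge to a closed integral current whose tangent planes are complex and positively oriented.
By King's theorem \cite{Ki}, and the Remmert--Stein theorem at the singular points, this is an effective divisor $C_j$.
It represents the class of the filled cycles.
The area of $v_\nu$ is asymptotic to the integral of the Kähler form, so the mass of the atom is the area of $C_j$.
Monotonicity gives Hausdorff convergence away from the boundary.
There are no atoms on $\partial I$, because there are no curves there.

Stokes' theorem gives the jump in the flux.
Applied over a small ball disjoint from $C_j$, it shows that a segment which misses $C_j$ continues through the level $t_j$.
Finally, (3) follows from \eqref{eq:energy}.
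\end{proof}

\subsection{Vertical classes}

Fix a compact family of necks and a bound on the degree.
The constant $\epsilon_1$ above can be chosen uniformly over the family.

\begin{definition}
A stable $J_T$-holomorphic sphere is {\bf vertical} if its horizontal energy in $I$ is at most $\epsilon_1/2$, and {\bf horizontal} otherwise.
\end{definition}

By Lemma \ref{lem:compact}, the horizontal energy of vertical curves in $I$ tends to zero uniformly as $T\to\infty$.
For large $T$ they therefore form an open and closed subset of the space of stable maps.
Their area is bounded by \eqref{eq:energy}, so this subset is compact, even if the necks are not symplectic.

After a sufficiently small generic domain-dependent perturbation, every solution near this subset again has small horizontal energy in $I$.
The construction of Section \ref{sec:gw} uses only compactness and $c_1=0$, so it applies to these solutions and defines classes $z_d^{v}$.
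The same construction for a homotopy shows that $z_d^v$ is independent of large $T$ and of the other choices, and is invariant under deformation of the family.

For a generic symplectic neck, no $S_t$ with $t\in I$ contains a curve, and so every sphere is vertical for large $T$.
Hence $z_d^v$ restricts to $n_d$ times a line in each fibre of any family.
As in Lemma \ref{lem:hom}, the class $z_d^v-(n_d/n_1)z_1^v$ defines a homomorphism
\[ c_d^v:\Gamma_0\to H_3(M). \]
Since $\Gamma$ is abelian, it does not depend on the path used to move the base point.
For a loop of symplectic necks we have
\begin{equation}\label{eq:split}
z_d=z_d^v+z_d^h,
\end{equation}
where $z_d^h$ is the contribution of the horizontal curves.

\subsection{Vertical classes have finite type}

\begin{proposition}\label{prop:finite}
If $\fh\in\Gamma_0$ and $m\ge16d+4$, then $c_d^v\big((1-g)^m\fh\big)=0$.
\end{proposition}
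\begin{proof}
We use Lemma \ref{lem:kummer}.
For each $\eps\in\{0,1\}^m$, build a loop of necks $\cE^\eps$ whose part in $I$ has five consecutive pieces:
\begin{enumerate}
\item a fixed segment leading to $S^\flat$;
\item a product with $P$, carrying the path $J^\eps_\tau$, followed by the gluing map $\hat g^\eps$;
\item the loop $\fh$, based at the constant neck $S^\flat$;
\item the reverse of (2);
\item a fixed segment leading back.
\end{enumerate}
This loop represents $g^{|\eps|}\fh$.

Let $\mathfrak B_i$ be the part of pieces (2) and (4) lying over $\Sigma_i$.
We choose $J$ and the metrics so that changing $\eps_i$ changes nothing outside $\mathfrak B_i$.
We require the same of the domain-dependent perturbations.
Any perturbation on a single $\cE^\eps$ is a sum of restrictions of such perturbations, by a partition of unity.
So a generic one is regular for all $\eps$ at once.

A vertical curve of degree at most $d$ has limiting flux at most $d/|I|\le4d$, by Lemma \ref{lem:compact}(3).
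It therefore converges to at most $8d$ vertical segments.
Each segment passes through piece (2) over one point of $S^\flat$, and through piece (4) over one point.
For large $T$ we conclude that the curve meets at most $16d$ of the regions $\mathfrak B_i$.
If it misses $\mathfrak B_i$, it remains a vertical solution, with the same orientation, when $\eps_i$ is changed.
Its degree is also unchanged, being determined up to $o(1)$ by the flux and the area outside $I$.

Next we choose constraints.
Let $Q$ be a rational cycle in $M$ which meets the neck in a product $Q_P\times[a,\frac12]$.
Subdivide $Q_P$ so that each simplex lies over at most one of the $\Sigma_i$.
Then, as chains,
\[ \hat g^\eps Q_P=Q_P+\sum_i\eps_i(\hat g_iQ_P-Q_P). \]
The variation of $\fh$ vanishes.
So for each cycle on the right, the products of that cycle with $S^1$ at the two ends of piece (3) are joined by a chain in piece (3).
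We can take this chain to be a product over the base point.
Combining these chains with $Q\times S^1$ in the other pieces gives a cycle $Q^\eps\subset\cE^\eps$, which meets the fibre in the class of $Q$.
It is a combination of fixed chains whose coefficients are affine functions of $\eps$.

Apply this construction to a three-cycle $Q$, and to two cycles dual to $H$, all in general position.
The number
\[ \Phi_d(\eps):=z_d^v(\cE^\eps)\cdot Q^\eps \]
is $d^{-2}$ times a finite signed count of vertical curves whose three marked points lie on these three cycles.
Expand each coefficient into its constant and linear terms.
Each resulting contribution depends on at most $16d$ of the $\eps_i$ through the curve, and on at most three more through the coefficients.
Since $m>16d+3$, it is independent of some $\eps_i$, and it cancels from the alternating sum over $\eps$.
Thus $\sum_\eps(-1)^{|\eps|}\Phi_d(\eps)=0$, and likewise for $\Phi_1$.

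Finally, $\Phi_d(\eps)-(n_d/n_1)\Phi_1(\eps)=c_d^v(g^{|\eps|}\fh)\cdot[Q]$, up to a universal sign.
We obtain
\[ \sum_{k=0}^m(-1)^k\binom mk\,c_d^v(g^k\fh)\cdot[Q]=0 \]
for every three-cycle $Q$, as required.
\end{proof}

\section{Computing the horizontal curves}\label{sec:hor}

\subsection{Loops of symplectic necks}\label{subsec:loops}

Fix $b\ge2$ and put $K:=16b+7$.
Choose $p\ge8(b+8K)$ with $p\equiv-3b\pmod8$, and let $V=V_0,\dots,V_K$ be as in Lemma \ref{lem:roots}.
Write $b_k:=b+8k$.
Then
\[ w_t\cdot V_k=b_k-pt, \]
which vanishes at the level $t_k:=b_k/p\le\frac18$.
In this section $t_k$ always denotes these levels.

By monotonicity there is $\hbar>0$ such that any non-constant holomorphic curve meeting the level $-\frac14$ has area at least $\hbar$ in $\{|t+\frac14|<\frac18\}$.
This constant does not depend on the neck or on $T$.
We choose $a$ so small that
\begin{equation}\label{eq:a}
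2ap<\min(\hbar,\tfrac1{16}).
\end{equation}

For each $k$, choose a very general period $\Pi_k$ orthogonal to $V_k$, with $(t_k,\Pi_k)\in\cD$.
Its Picard lattice is $\langle V_k,E_1,E_2,E_3\rangle$.
Let $\Pi_k(\lambda)$ be a holomorphic disk of periods through it, transverse to $V_k^\perp$.

An irreducible curve on a K3 surface has square at least $-2$.
If its $w_t$-degree is at most $b$, its projection to $\langle w_t,\Pi\rangle$ is bounded.
So only finitely many classes can be represented by such curves for $(t,\Pi)$ near $(t_k,\Pi_k)$.
It follows that for small $\rho$, and for $|\lambda|\le\rho$ and $t$ near $t_k$, such a curve in the orbifold exists only if $\lambda=0$.
Its class is then $V_k$ for $t<t_k$, and $-V_k$ for $t>t_k$.
We also take $\rho$ small enough that only the wall of $V_k$ meets this neighbourhood.

The walls have codimension at least two in $\cD_{t_k}$.
So we can join $\Pi_S$ to $\Pi_k(\rho)$ by a path in $\cD_{t_k}$ avoiding them.
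For small $\delta$, the same path avoids the walls in $\cD_t$ whenever $|t-t_k|\le4\delta$.

We define the {\bf reference neck} as follows.
For each $k$, its period runs out along this path, stays at $\Pi_k(\rho)$ for $|t-t_k|\le3\delta$, and returns along the same path.
Away from the stationary intervals and the two ends, we then perturb the period slightly and generically.
This neck is connected to the trivial one through symplectic necks.
For $t\in I$, its orbifolds contain no curves of degree at most $b$.
We use it to fix the data outside $I$ in Section \ref{sec:long}.

Let $\chi(t)$ equal $1$ for $|t-t_k|\le\delta$ and $0$ for $|t-t_k|\ge2\delta$, with $\chi'\ne0$ wherever $0<\chi<1$.
For $s\in\R/\Z$, modify the reference neck near $t_k$ by taking the period to be $\Pi_k(\lambda(t,s))$, where
\begin{equation}\label{eq:lambda}
\lambda(t,s):=\rho\big(1-\chi(t)+\chi(t)\exp(2\pi is)\big).
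\end{equation}
This defines a loop $\fh_k$ of symplectic necks.
The function $\lambda$ vanishes only when $s=\frac12$, at two levels $t_k^-<t_k<t_k^+$.
The loop links the wall of $V_k$ once, so it covers its meridian up to sign.
By choosing the direction of the loop and the circle bundle suitably, we arrange that
\[ \fh_k=g^k\fh_0\quad\text{in }\Gamma. \]

\subsection{The local model}

We now choose $J$ carefully on the loop $\fh_0$.
First we check that certain classes are represented by irreducible curves.

\begin{lemma}\label{lem:irred}
Suppose that the Picard lattice at $(\Pi,\kappa)\in\cT$ is generated by the $E_i$ together with one or both of $V$ and $D$, and that $\kappa$ is positive on those that occur.
Then they are represented by smooth rational curves which avoid the singular points.
\end{lemma}
\begin{proof}
Let $jV+j'D+\sum m_iE_i$ be an irreducible curve other than the $E_i$, on the resolution.
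Its square is at least $-2$, and $V\cdot D>0$, so $jj'\ge0$.
Positivity of $\kappa$ then gives $j,j'\ge0$, not both zero.
The class $V$ is effective by Riemann--Roch.
An effective representative therefore has exactly one component other than the $E_i$, of the form $V+\sum m_iE_i$.
Its square is at least $-2$, so all $m_i$ vanish.
The same argument applies to $D$.
\end{proof}

\begin{lemma}\label{lem:model}
We can choose $J$ on $\fh_0$, together with an open set $U\subset S$ containing disjoint balls $U_1,\dots,U_{b+p}$ centred on $D$, so that the following hold.
\begin{enumerate}
\item For $t\le t_0-\delta$, the vertical cylinders identify every neck in the loop with $N$.
Over each $U_j$, the structure $J$ is the complex structure of $N$.
\item The set $U$ is identified with a neighbourhood of the zero section $V$ in $\cO(-2)\to\CP1$, with base and fibre coordinates $(\zeta,r)$.
The sphere $V$ meets $D$ only at the centres $\zeta_j$ of the balls.
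On $U_j$ the coordinates are holomorphic, and $D=\{\zeta=\zeta_j\}$.
\item Over $U$, for $\delta\le t_0-t\le3\delta$, the coordinate $X$ of \eqref{eq:conic} extends from the balls to an equivariant fibre coordinate with values in $\zeta^*\cO(p)$.
In local holomorphic trivializations, $J$ has the $(1,0)$-forms
\[ d\zeta,\qquad dr-\lambda(t,s)\eta,\qquad dX. \]
Here $\eta\in\Omega^{0,1}(\CP1,\cO(-2))=\Omega^2(\CP1;\C)$ is a non-negative form of integral $1$.
It vanishes near the $\zeta(U_j)$, and the set $\{\eta>0\}$ is connected.
Over its support, $t$ is an increasing function of $|X|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $t$ slightly less than $t_0$, the orbifolds with periods $\Pi_0(\lambda)$ form a holomorphic family independent of $t$.
Call its central fibre $S''$.
By Lemma \ref{lem:irred}, $S''$ contains a smooth rational curve $V$.
Since the disk of periods is transverse to $V^\perp$, the family near $V$ is the simultaneous resolution of the $A_1$ singularity \cite{BW}.
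After reparametrizing $\lambda$, its fibres are thus the affine $\cO(-2)$-bundles over $\CP1$ with class $\lambda\in H^1(\cO(-2))=\C$.
Any Dolbeault representative $\eta$ of the generator gives a smooth trivialization in which the $(1,0)$-forms are $d\zeta$ and $dr-\lambda\eta$.

Next we position $D$.
The lattice $\langle V,D\rangle$ has signature $(1,1)$.
A very general period orthogonal to it, together with $\kappa=V+D$, gives a point of $\cT$.
On the corresponding orbifold $S'$, both $V$ and $D$ are smooth rational curves.

The locus $\{\Pi\perp D,\ \kappa\cdot D>0\}\subset\cT$ is connected, since it is determined up to scaling $\kappa$ by a positive three-plane not orthogonal to $D$.
The same holds for $V$.
By Lemma \ref{lem:irred}, a generic path in the first locus joins $S$ to $S'$ while keeping $D$ a smooth curve.
A generic path in the second joins $S'$ to $S''$ while keeping $V$ a smooth curve.

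Trivialize the family along the first path, preserving $D$.
On $S'$, perturb $D$ by cut-off holomorphic translations near its tangencies with $V$.
It then meets $V$ transversely in exactly $b+p$ points, and is holomorphic near them.
Trivialize along the second path, preserving $V$.
Both trivializations can be taken holomorphic near the points which correspond to these intersections.
Finally, on $S''$, use an isotopy which preserves $V$ and is holomorphic near these points to make $D$ a fibre of $\zeta$ near each of them.
We then choose $\eta$ to vanish near the points.

The diffeomorphisms from $S$ to the fibres of the universal family which are holomorphic near our $b+p$ points form a Serre fibration over $\cT$.
Since $\cT$ is simply connected, we can replace our path, followed by the segment from $\lambda=0$ to $\lambda=\rho$, by the path of the reference neck up to level $t_0-3\delta$, keeping the final diffeomorphism.
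On $[a,2a]$ we keep the trivialization close to the identity.
We take the resulting trivialization to define the vertical cylinders, and take the $U_j$ to be small balls on which it is holomorphic.
This gives (2), and allows us to choose $J$ as in (1).

For (3), note that the line bundle in which $X$ takes values has degree $-e\cdot V=p$ on $V$.
So $X$ extends from the balls to $U$, and we are free to choose its norm away from the balls.
The stated forms define a structure $J$ of the required kind, which we extend to the rest of the loop.
\end{proof}

We choose the trivializations over the balls so that, in \eqref{eq:conic}, $Z$ takes values in $\zeta^*\cO(b)$ and $f=f(\zeta)$ is a section of $\cO(b+p)$ with simple zeroes at the $\zeta_j$.
Define the {\bf model region}
\[ \mathcal R:=\big(\pi^{-1}(U)\cap\{\delta<t_0-t<3\delta\}\big)\cup\bigcup_j\big(\pi^{-1}(U_j)\cap\{-\tfrac14<t<t_0-\delta\}\big). \]
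On $\mathcal R$, the stretched structure $J_T$ has the same description as $J$, once we multiply $X$ by $\exp(2\pi T\beta(t))$ and divide $Z$ by the same factor.
We use these rescaled coordinates from now on.

\subsection{Locating the horizontal curves}

\begin{lemma}\label{lem:locate}
Let $T$ be sufficiently large.
If the loop $\fh_k$ contains a horizontal curve of degree $d\le b$, then $k=0$ and $d=b$.
Moreover the curve lies in $\mathcal R$, and its projection has class $V$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:compact} to a sequence of such curves $u_\nu$ with $T_\nu\to\infty$.
The limit has at least one divisor, so $s\to\frac12$.
The divisors are $m^-V_k$ at level $t_k^-$ and $-m^+V_k$ at level $t_k^+$, where $m^\pm\ge0$ are not both zero.
Let $\ell_0$ be the flux between these two levels.
The flux is then $\ell_0+m^-p$ below them and $\ell_0+m^+p$ above.
So the area in $I$ converges to
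\[ m^-(b_k-2ap)+m^+\big(\tfrac25p-b_k\big)+\ell_0|I|. \]
This is at most $b$.
Using $p\ge8b_k$ and \eqref{eq:a}, we conclude that
\[ m^+=0,\qquad k=0,\qquad m^-=1,\qquad\ell_0=0. \]

The area outside $I$ is therefore at most $2ap+o(1)$, which is less than $\hbar$ for large $\nu$.
So $u_\nu$ misses the level $-\frac14$.
It also misses the level $t_0-\delta$, because no vertical segment lies above $t_0^-$.
Being connected, it lies between these two levels.
There $H=\pi^*h$, so its degree is the area of $\pi\circ u_\nu$ with respect to a Kähler form on $S$ of class $h$.

Cut $u_\nu$ at good levels converging to $2a$.
The upper part contributes $h\cdot V+o(1)=b+o(1)$ to the degree.
On the lower part, the complex structures of the $S_t$ are close to that of $S$, so they are tamed by our Kähler form.
The lower part thus contributes at least a constant times the area of its projection.
Since $d\le b$, that area tends to zero.
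Hence $d=b$, and the projection has class $V$.

By monotonicity, the projection of the lower part converges to the finitely many points underlying the vertical segments.
These points lie on $V$, by Lemma \ref{lem:compact}(4).
Over a small ball around any one of them, the lower part has positive flux through its boundary.
If the ball missed $D$, the circle action over it would be a product, and Stokes' theorem would make this flux $o(1)$.
So each point lies on $V\cap D$, and is the centre of some $U_j$.
It follows that $u_\nu\subset\mathcal R$ for large $\nu$.
\end{proof}

\subsection{The count}

\begin{proposition}\label{prop:count}
For large $T$, the horizontal curves of degree $b$ in $\fh_0$ are regular, and form $\binom{b+p}{b}$ orbits of the circle action.
They sweep out a $3$-cycle in $N$ whose class in $H_3(M)$ is non-zero.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:locate}, such a curve lies in $\mathcal R$, and $\zeta$ restricts to a holomorphic map of degree $1$ on it.
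The fibres of $\zeta$ contain no compact curves.
So the curve is a section over $\CP1$, and the equations for it are
\begin{equation}\label{eq:section}
\bar\partial X=0,\qquad\bar\partial Z=0,\qquad XZ=f,\qquad\bar\partial r=\lambda(t,s)\eta.
\end{equation}
On the support of $\eta$, the level $t$ is a function of $|X|$.
We extend $\chi(t)$ to all values of $|X|$, by $0$ below the model range and by $1$ above it, and solve \eqref{eq:section} globally.

The first three equations say that $X=cX_\Delta$, where $c\in\C^*$ and $X_\Delta$ is a fixed section of $\cO(p)$ vanishing on a $p$-element subset $\Delta\subset\{\zeta_j\}$.
Since $H^0(\cO(-2))=0$, the last equation has at most one solution.
It has one precisely when $\int\lambda\eta=0$.
By \eqref{eq:lambda}, this condition reads
\begin{equation}\label{eq:obs}
1-\bar\chi+\bar\chi\exp(2\pi is)=0,\qquad\text{where }\bar\chi:=\int_{\CP1}\chi(t)\,\eta.
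\end{equation}
That is, $s=\frac12$ and $\bar\chi=\frac12$.

As a function of $\log|c|$, the average $\bar\chi$ is non-decreasing and runs from $0$ to $1$.
When $\bar\chi=\frac12$, the function $\chi(t)$ takes the value $\frac12$ somewhere on the connected set $\{\eta>0\}$, so $\bar\chi'>0$.
For each $\Delta$, the solutions therefore form a single circle, parametrized by $\arg c$.

These solutions lie in $\mathcal R$ for large $T$.
Indeed, away from fixed small disks around the $\zeta_j$, the function $\log|X_\Delta|$ is bounded, so $t=t_0^-+O(1/T)$ there.
Hence $\lambda=O(1/T)$ on the support of $\eta$, and $r=O(1/T)$ everywhere.
Over the disks we have $t\le t_0^-+O(1/T)$.
Also $Z$ is small, because $|c|$ is large, and so $t>-\frac14$.
The solutions are horizontal, and have degree $h\cdot V=b$.

The linearization of \eqref{eq:section} is block triangular.
Deformations of $(X,Z)$ are sections of the vertical tangent bundle of $\{XZ=f\}$, which the $\C^*$-action trivializes along the curve.
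This block has kernel $\C$ and no cokernel.
The other block is $\bar\partial$ on $\cO(-2)$, which has no kernel and has cokernel $\C$.
By \eqref{eq:obs}, the induced map to this cokernel is
\[ (\delta\log|c|,\ \delta\arg c,\ \delta s)\ \longmapsto\ -2\rho\bar\chi'\,\delta\log|c|-\pi i\rho\,\delta s. \]
It is surjective, so the curves are regular.
The orientation it induces on the circle is the same for every $\Delta$.

Each circle sweeps out a $3$-cycle of the kind considered in Lemma \ref{lem:period}.
The period of $\Omega_Y$ on their sum is thus a non-zero multiple of $\binom{b+p}{b}\int_V\Omega_S$.
This is non-zero by Lemma \ref{lem:roots}.
By Lemma \ref{lem:period}, the sum is non-zero in $H_3(M)$.
\end{proof}

\subsection{Completing the proof}

Concatenate the loops $\fh_k$ and their reverses to form a loop of symplectic necks
\[ \fh:=\sum_{k=0}^K(-1)^k\binom Kk\fh_k=(1-g)^{16b+4}\,(1-g)^3\fh_0, \]
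and let $\varphi_b\in G$ be its monodromy.
By Lemma \ref{lem:var}, both $(1-g)^3\fh_0$ and $\fh$ lie in $\Gamma_0$.
In particular $\varphi_b\in\cI$.

By Proposition \ref{prop:finite}, we have $c_d^v(\fh)=0$ for all $d\le b$.
By Lemma \ref{lem:locate}, there are no horizontal curves of degree less than $b$, and in particular none of degree $1$.
Equation \eqref{eq:split} now gives
\[ c_d(\varphi_b)=0\ \text{ for }d<b,\qquad c_b(\varphi_b)=z_b^h. \]
The loop $\fh_0$ occurs exactly once in $\fh$, and no other $\fh_k$ has horizontal curves of degree $b$.
So $z_b^h$ is the class swept out by the regular curves of Proposition \ref{prop:count}, which is non-zero.

The sequence $(\varphi_b)$ is therefore triangular.
Together with Lemma \ref{lem:fg}, this proves Theorem \ref{thm:tri}, and hence Theorem \ref{thm:main}. \qed

\appendix

\section{List of notation}

\begin{center}
\begin{tabular}{rp{4.3in}}
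$G$, $\cI$ & The symplectic mapping class group of $M$, and its Torelli subgroup.\\
$z_d$, $c_d$ & The class swept out by spheres of degree $d$, and its normalization.\\
$S$, $D$, $P$ & The K3 orbifold, the curve under the fixed locus, and the circle bundle.\\
$h$, $e$, $w_t$ & Classes on $S$, with $w_t=h+te$ the reduced symplectic class.\\
$\cT$, $\cD$ & Marked Kähler K3 orbifolds, and periods compatible with $w_t$.\\
$\Gamma$, $\Gamma_0$ & Loops of necks, and those with zero variation.\\
$g$, $V_k$ & The unipotent isometry, and the roots $g^kV$.\\
$t$, $s$, $T$ & The moment map, the loop parameter, and the stretching parameter.\\
$I$, $\ell$ & The middle range of levels, and the flux.\\
$z_d^v$, $z_d^h$ & The contributions of vertical and horizontal curves.
\end{tabular}
\end{center}

\end{document}
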